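# Large-data global regularity for the quasilinear Korteweg–de Vries equation and the one-dimensional Euler–Korteweg system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth solution of the Hamiltonian quasilinear KdV equation on the line exists as long as its values stay in a compact set on which the dispersion is nondegenerate. We prove the same for the Euler–Korteweg system with arbitrary capillarity and pressure, on the line and on the circle: a smooth solution can break down only through vacuum or infinite density. No smallness, sign condition or integrability is assumed. The conservation laws then give global well-posedness for explicit classes of large data, and for all data under simple growth conditions. The conditional stability theorems for Euler–Korteweg waves become unconditional.

## 1. Introduction

We study the quasilinear KdV equation
$$v_t+\partial_x\Big(p(v)+\sqrt{\kappa(v)}\,\partial_x\big(\sqrt{\kappa(v)}\,v_x\big)\Big)=0 \tag{qKdV}$$
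and the system that motivated it, the Euler–Korteweg system
$$\rho_t+(\rho u)_x=0,\qquad u_t+\big(\tfrac12u^2+G'(\rho)\big)_x=\big(\kappa(\rho)\rho_{xx}+\tfrac12\kappa'(\rho)\rho_x^2\big)_x. \tag{EK}$$
In (qKdV), $p$ and $\kappa>0$ are smooth on an open interval $\mathcal O\ni0$. In (EK), $G$ and $\kappa>0$ are smooth on $(0,\infty)$. Both equations are reversible, so we consider $t\ge0$.

### 1.1 Previous results

We use the following local theory.

**(L1)** (Mietka [M, Theorem 1 and Remark 1].) Let $k\ge4$ be an integer. Each $v_0\in H^k(\mathbb R)$ with values in $\mathcal O$ generates a unique maximal solution $v\in C([0,T^*);H^k)$ of (qKdV), depending continuously on $v_0$. It can be continued as long as its norm stays bounded and its values stay in a compact subset of $\mathcal O$.

**(L2)** (Benzoni-Gavage–Danchin–Descombes [BDD2] on the line, Berti–Maspero–Murgante [BMM] on the circle.) Let $n\ge4$ be an integer. The same statement holds for (EK), with $\rho$ and $(0,\infty)$ in place of $v$ and $\mathcal O$, in these spaces:

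- $H^{n+1}\times H^n$ on a circle;
- $(\underline\rho,\underline u)+H^{n+1}\times H^n$ on the line.

Here $(\underline\rho,\underline u)$ is a smooth travelling wave converging exponentially, with all derivatives, to states $(\rho_\pm,u_\pm)$ with $\rho_\pm>0$. It may be a constant, a solitary wave or a diffuse interface ($\rho_+\ne\rho_-$). By Galilean invariance we take it to be stationary.

The energies control only $v\in H^1$ and $(\rho,u)\in H^1\times L^2$, well below any known local theory. Global existence was known in cases that reduce to semilinear equations. These include (qKdV) with constant $\kappa$ [KPV2], and (EK) away from vacuum with $\kappa\propto\rho^{-1}$ (the Madelung transform) or $\kappa\propto\rho^{-5}$ [BS].

For general $\kappa$, the best results I know are the following.

- For (qKdV), there is (L1), and Iandoli's local theory for more general Hamiltonians [I].
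- For (EK), small perturbations exist for long times in dimension one [BDD1]. Small localized irrotational data are global in dimensions $d\ge3$ (Audiard–Haspot [AH]). See [KTY] for a recent account and lifespan bounds for $d\ge2$.
- For cubic quasilinear Schrödinger equations on the line, Ifrim and Tataru [IT] proved global existence for small data when the equation is phase invariant, conservative and defocusing.

Audiard [A1] describes global well-posedness of (EK) as mostly open in every dimension. Accordingly, the orbital stability theorems of [BDDJ] and [BMR] hold only for as long as the solution exists.

### 1.2 New results

**Theorem 1.** *If the maximal solution in (L1) takes its values in a compact subset of $\mathcal O$, then $T^*=\infty$. Moreover $\|v(t)\|_{H^2}\le Ce^{Ct}$.*

**Corollary 2.** *Let $k\ge4$. Equation (qKdV) is globally well posed in $H^k(\mathbb R)$:*

*(a) for data small in $H^1$, whatever $p$ and $\kappa$ are;*

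*(b) for all data, if $\mathcal O=\mathbb R$ and, for some $m>-4$ and $c>0$,*
$$\kappa(s)\ge c(1+|s|)^m,\qquad \limsup_{|s|\to\infty}|s|^{-m-6}\int_0^sp\le0 .$$

For $m=0$ the exponent is sharp, since finite-time blow-up occurs for $\kappa=1$, $p=v^5$ [MM].

**Theorem 3.** *On the line or on a circle, if the density of the maximal solution in (L2) stays in a compact subset of $(0,\infty)$, then $T^*=\infty$.*

This hypothesis cannot be dropped either: see the blow-up example in [A2]. It can be checked from the energy, as follows.

Let $\mathsf j$ be the constant $\underline\rho\,\underline u$ on the line, and let $\mathsf j=0$ on a circle. Put $\mathcal G=G-\mathsf j^2/(2\rho)$. Adding an affine function to $G$ does not change (EK). On the line, integrating the profile equation shows that this function can be chosen so that
$$\tfrac12\kappa(\underline\rho)\underline\rho_x^2=\mathcal G(\underline\rho),\qquad \mathcal G(\rho_\pm)=\mathcal G'(\rho_\pm)=0. \tag{1}$$
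We make this choice. The conserved energy is
$$\mathcal E=\int \tfrac12\kappa(\rho)\rho_x^2+\tfrac12\rho\,(u-\mathsf j/\rho)^2+\mathcal G(\rho)\,dx .$$

**Corollary 4.** *Suppose $\mathcal G\ge0$ on an interval $(\rho_1,\rho_2)$, $0\le\rho_1<\rho_2\le\infty$, that contains the closure of the range of the initial density. The solution of (EK) is global if, for $i=1,2$,*
$$\mathcal E<\sum_\pm\Big|\int_{\rho_\pm}^{\rho_i}\sqrt{2\kappa\mathcal G}\Big|\quad\text{on the line},\qquad 
\sqrt{L\mathcal E/2}<\Big|\int_{\bar\rho}^{\rho_i}\sqrt\kappa\Big|\quad\text{on }\mathbb R/L\mathbb Z,$$
*where $\bar\rho$ is the mean density. In particular:*

*(a) If $G''>0$ and $\kappa\ge c\rho^{-2}$, all periodic data, and all data with a constant reference state, are global.*

*(b) For every $\kappa$, data close in $H^1\times L^2$ to a constant state with $G''>0$, or to a diffuse interface with $\mathcal G''(\rho_\pm)>0$, are global.*

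Closeness in $H^1$ to the translates of a wave also confines the density. So, for data as in (L2), Theorem 3 removes the existence proviso from the (EK) stability theorems of [BDDJ, BMR], including those for periodic waves.

Theorem 3 follows from a result on a general class of quasilinear Schrödinger flows. Let $\mathbb D$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$. Let $g$ be a smooth Riemannian metric on an open set $\Omega\subset\mathbb R^2$, with Levi-Civita connection $\nabla$ and rotation $J$ by $\pi/2$. Consider maps $\phi(t,\cdot):\mathbb D\to\Omega$ satisfying
$$\phi_t+U(x)\phi_x=a(\phi)\,J\nabla_x\phi_x+X(x,\phi). \tag{S}$$
The functions $a>0$ and $U$ and the vector field $X$ are smooth. If $\mathbb D=\mathbb R$, we assume that $U'$, $\partial_xX$ and $da(X)$ vanish for $|x|\ge x_0$. Let $\Sigma\subset\Omega$ be a set on which $g,g^{-1},a,a^{-1},X$ are bounded with all derivatives.

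**Theorem 5.** *Let $n\ge4$ and $T<\infty$. Let $\phi:[0,T)\times\mathbb D\to\Sigma$ be a classical solution of (S) with $\phi_x\in C([0,T);H^n)$ and $X(\cdot,\phi(0,\cdot))\in L^2$. Then $\sup_{t<T}\|\phi_x(t)\|_{H^n}<\infty$.*

For constant $a$ and $U=X=0$, (S) is the Schrödinger map equation, whose global regularity in one dimension is known (see [CSU]). Variable $a$ is the new case. It includes the superfluid film equation.

**Corollary 6.** *Let $G\in C^\infty(\mathbb R)$ be real with $\liminf_{s\to+\infty}G(s)/s^4\ge0$. Then*
$$i\Psi_t+\Psi_{xx}+(|\Psi|^2)_{xx}\Psi=G'(|\Psi|^2)\Psi$$
*has a global smooth solution for every datum in $H^\infty(\mathbb D)$.*

We do not prove global regularity for (qKdV) on the circle, where the Airy estimates used below are not available. We also do not prove well-posedness for data that lie only in the energy space.

### 1.3 Method

A solution-dependent change of variables makes the dispersion constant. We then construct a modified energy one derivative above the conserved one. If the corresponding norm is at most $N$, we show that this energy changes by $O(N^2\tau)$ over a time $\tau$. Here $\tau\sim N^{-3/2}$ for (qKdV) and $\tau=N^{-1}$ for (S). This is exactly enough for a linear Gronwall inequality.

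The gain comes from the form of the uncancelled terms. For (qKdV) the term is quintic, and five frequencies of equal modulus cannot sum to zero. For (S) the terms have type $\psi^3\bar\psi$, and each interaction is either transversal or nonresonant.

The individual tools have precedents: flattening diffeomorphisms [BBM], gauges and moving frames [LP, CSU], frequency-dependent time intervals [BGT, KT], and their combination with modified energies [CHT].

## 2. Tools

Let $D=-i\partial_y$. Set $f_{\le K}=m(D/K)f$, where $m$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Sums in $K$ run over $2,4,8,\dots$, and $f_K=f_{\le K}-f_{\le K/2}$. The *spectrum* of a function is the support of its spatial Fourier transform. We often use $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{H^1}$.

Let $\mathcal L$ be $\partial_t+\partial_y^3$ on $\mathbb R$, or $\partial_t-i\partial_y^2$ on $\mathbb D$. For a compact time interval $I$, put
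$$\|f\|_{Y(I)}=\|f\|_{L^\infty_IL^2}+\|\mathcal Lf\|_{L^1_IL^2}.$$

**Lemma 7.** *Let $K\ge1$. For the Airy operator:*

- **(A1)** $\|f\|_{L^6_IL^\infty}\lesssim\|f\|_{Y(I)}$.
- **(A2)** $K^{1/6}\|f\|_{L^6_IL^6}+K^{1/4}\|f\|_{L^4_IL^\infty}\lesssim\|f\|_{Y(I)}$ *if $|\xi|\gtrsim K$ on the spectrum of $f$.*
- **(A3)** $\|f_1f_2\|_{L^2_IL^2}\lesssim K^{-1}\|f_1\|_{Y(I)}\|f_2\|_{Y(I)}$ *if $\big||\xi_1|-|\xi_2|\big|\gtrsim K$ on the spectra.*

*For the Schrödinger operator, when $|I|\le1/K$:*

- **(S1)** $\|f\|_{L^4_IL^\infty}\lesssim\|f\|_{Y(I)}$ *if the spectrum lies in $[-2K,2K]$.*
- **(S2)** $\|f_1f_2\|_{L^2_IL^2}\lesssim K^{-1/2}\|f_1\|_{Y(I)}\|f_2\|_{Y(I)}$ *if the spectra lie in intervals at distance $\gtrsim K$.*

*Proof.* By Duhamel's formula and Minkowski's inequality, it suffices to treat free solutions. Then (A1) and (A2) are the Strichartz estimates of [KPV1], and (S1) is classical on $\mathbb R$.

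On $\mathbb T$, van der Corput's second derivative test bounds the frequency-truncated Schrödinger kernel by $C(K|t|^{1/2}+|t|^{-1/2})\lesssim|t|^{-1/2}$ for $|t|\le1/K$. The $TT^*$ argument gives (S1), as in [BGT].

On $\mathbb R$, (A3) and (S2) follow from Plancherel's theorem. Indeed, the maps $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\xi_1^s+\xi_2^s)$, $s=3,2$, are at most two-to-one on the spectra, with Jacobians of size $\gtrsim K^2$ and $\gtrsim K$ respectively.

On $\mathbb T$, fix $\xi_1+\xi_2$. The time frequencies $\xi_1^2+\xi_2^2$ are then separated by $\gtrsim K$. An exponential sum with such frequencies and amplitudes $c_j$ has squared $L^2(I)$ norm $\lesssim(|I|+K^{-1})\sum|c_j|^2$. This gives (S2). ∎

The next lemma reduces a multilinear integral with a rough coefficient to interactions of narrow frequency bands.

**Lemma 8.** *Fix $0<\delta\le10^{-3}$. Let $M(f)$ be a monomial of degree $d$ in $f,\bar f,f_y,\bar f_y$ with exactly two differentiated factors. Let $N\ge1$ and $f\in C(I;H^1)$. Suppose that, on $I$,*
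$$\|f\|_2\lesssim1,\quad\|f\|_{H^1}\le N,\quad\|c\|_\infty\lesssim1,\quad\|c_y\|_\infty\lesssim1+\|f\|_\infty .$$
*Then, with $c^K=c_{\le\delta K/2}$,*
$$\Big|\int_I\!\int cM(f)\Big|\lesssim N\int_I(1+\|f\|_\infty)^{d-1}dt+\sum_{(m_j)}\sum_KK^2\Big|\int_I\!\int c^Kf_1^*\cdots f_d^*\Big|. \tag{2}$$
*Here $f_j=m_j(D/K)f$, and $f_j^*$ is $f_j$ or $\bar f_j$ as in $M$. The tuples $(m_j)$ range over a finite set independent of $K$. Each $m_j$ is smooth and supported in $[\xi_j-\delta,\xi_j+\delta]\cap[-2,2]$, where $\max_j|\xi_j|\ge1/3$.*

*Proof.* Write
$$M(f)=M(f_{\le1})+\sum_K\big(M(f_{\le K})-M(f_{\le K/2})\big).$$
The first term is covered by the first term on the right of (2). The $K$-th difference is a sum of $d$ products, each with one factor formed from $f_K$ and the others from $f_{\le K}$ or $f_{\le K/2}$.

Placing the differentiated factors in $L^2$, each product has $L^1_y$ norm $\lesssim\min(K,N)^2\|f\|_\infty^{d-2}$. Also
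$$\|c-c^K\|_\infty\lesssim K^{-1}(1+\|f\|_\infty),\qquad\sum_KK^{-1}\min(K,N)^2\lesssim N.$$
So we may replace $c$ by $c^K$. Finally, split each factor by a smooth partition of unity in $\xi/K$, and write each derivative as $K\cdot iD/K$. The pieces of $f_K$ have $|\xi_j|\ge\frac12-\delta$. ∎

**Lemma 9.** *Let $h\ge0$ be continuous on $[0,T)$, let $E=\frac12h^2+O(1+h)$, and let $0<\tau(N)\le1/N$. Suppose that $E$ changes by $O(N^2\tau(N))$ across $I$ whenever $N\ge1$, $\sup_Ih\le N$ and $|I|\le\tau(N)$. Then $h(t)\le Ce^{Ct}(1+h(0))$.*

*Proof.* For any $I=[t_0,t_1]$, put $N=1+\sup_Ih$. By subdivision, the oscillation of $E$ on $I$ is $O(N^2|I|+N)$. Hence
$$N^2\le C\big(1+h(t_0)^2+N+N^2|I|\big).$$
For $|I|\le1/(2C)$ this gives $N\lesssim1+h(t_0)$. Now iterate. ∎

## 3. The quasilinear KdV equation

We prove Theorem 1. Normalize $p(0)=0$ and put $P(s)=\int_0^sp$. The quantities
$$\int v^2\,dx,\qquad H=\int\tfrac12\kappa(v)v_x^2-P(v)\,dx$$
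are conserved. On a compact range $|P(v)|\lesssim v^2$, so $\|v(t)\|_{H^1}\lesssim1$. In Steps 1–4, constants depend only on $p$, $\kappa$, this compact range and $\|v_0\|_{H^1}$.

### Step 1. Constant dispersion

Set
$$r=\kappa(v)^{-1/3},\qquad w=\int_0^v\kappa^{1/3},\qquad y=y_0(t)+\int_0^xr\,dx',\qquad u=w_y=\kappa(v)^{2/3}v_x .$$
Then $\int u^2dy=\int\kappa v_x^2dx\lesssim1$. In Steps 1–5, $r$ and $p$ are regarded as functions of $w$, and a prime means $d/dw$. Put $\ell=r'/r$. A dot is the time derivative at fixed $x$, and $\partial_t$ is taken at fixed $y$.

We have $\partial_x=r\partial_y$, $\dot v=r\dot w$ and $\sqrt\kappa\,v_x=r^{1/2}u$. So (qKdV) becomes
$$\dot w=-\partial_y\big(u_y+\tfrac12\ell u^2+p\big)=-u_{yy}-\ell uu_y-\tfrac12\ell'u^3-p'u .$$
Next, $\partial_y\dot y=\dot r/r=\ell\dot w$. Integrating gives, up to a function of $t$,
$$\dot y=-\ell u_y+\tfrac12(\ell'-\ell^2)u^2-\int_0^w\ell p'\,dw+\tfrac12\int_{-\infty}^y(\ell\ell'-\ell'')u^3\,dy' .$$
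At $x=0$ the right side is a continuous function of $t$ that does not depend on $y_0$. We take it as $y_0'(t)$, and the formula then holds exactly.

Put $b=\ell'-\frac12\ell^2$ and $e=p'-\int_0^w\ell p'$. In $w_t=\dot w-\dot yu$ the terms $\ell uu_y$ cancel, leaving
$$w_t=-u_{yy}-Vu,\qquad u_t+u_{yyy}=F:=-(Vu)_y, \tag{3}$$
where
$$V=b(w)u^2+e(w)-\tfrac12\int_{-\infty}^yb'(w)u^3,\qquad V_y=2buu_y+\tfrac12b'u^3+e'u .$$

The change of variables is $C^1$. On compact subintervals of $[0,T^*)$ we have $u\in L^\infty H^{k-1}$ and $u_t\in L^\infty L^2$, hence $u\in C_tH^2$. This justifies the calculations in Step 2.

### Step 2. A modified energy

From (3) and integration by parts, for smooth $h$ and $j\ge2$,
$$\frac d{dt}\int\tfrac12u_y^2=\int V_y\big(uu_{yy}-\tfrac12u_y^2\big),$$
$$\frac d{dt}\int h(w)u^j=(j-1)\int\big(h'u^ju_{yy}+jhu^{j-2}u_yu_{yy}-hu^jV_y\big).$$
Write $\equiv$ for equality up to $O(\int|u|^3+|u|^7)$. Since $\int hu^ju_y=-\frac1{j+1}\int h'u^{j+2}$, further integrations by parts give
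$$\begin{aligned}
\frac d{dt}\int\tfrac12u_y^2&\equiv\int-3buu_y^3-\tfrac{13}4b'u^3u_y^2-\tfrac52e'uu_y^2,\\
\frac d{dt}\int bu^4&\equiv\int-12buu_y^3-18b'u^3u_y^2,\\
\frac d{dt}\int eu^2&\equiv\int-3e'uu_y^2 .
\end{aligned}$$
Therefore
$$E=\int\tfrac12u_y^2-\tfrac14b(w)u^4-\tfrac56e(w)u^2\qquad\text{satisfies}\qquad \frac{dE}{dt}\equiv\frac54\int b'(w)u^3u_y^2. \tag{4}$$
Also $E=\frac12\|u\|_{H^1}^2+O(1+\|u\|_{H^1})$, because $\|u\|_2\lesssim1$.

### Step 3. Short-time bounds

Let $N\ge1$, $\sup_I\|u\|_{H^1}\le N$ and $|I|\le\tau(N):=\varepsilon N^{-3/2}$. We have $\|V\|_\infty\lesssim1+\|u\|_\infty^2$, and so
$$\|F\|_2\lesssim N(1+\|u\|_\infty^2). \tag{5}$$
By (A1) and Hölder's inequality, $Z=\|u\|_{L^6_IL^\infty}$ satisfies $Z\le C+C\varepsilon^{2/3}(1+Z^2)$. The same holds on every subinterval. Fix $\varepsilon$ small. Continuity in the endpoint of $I$ then gives
$$\|u\|_{L^6_IL^\infty}\lesssim1,\qquad\|F\|_{L^1_{I'}L^2}\lesssim N|I'|^{2/3}\quad\text{for all }I'\subset I. \tag{6}$$

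### Step 4. The energy increment

We claim that $E$ changes by $O(N^{1/2})=O(N^2\tau(N))$ across $I$.

The error in (4) contributes at most $C\int_I(1+\|u\|_\infty^5)\lesssim1$. To the main term apply Lemma 8, with $d=5$, $c=b'(w)$ and $\delta=10^{-3}$. By (6), the first term in (2) is $\lesssim N|I|^{1/3}\le N^{1/2}$.

Now fix $K$ and a tuple $(m_j)$, ordered so that $|\xi_1|\ge\dots\ge|\xi_5|$. The integral in (2) vanishes unless $|\sum\xi_j|\le6\delta$. Since $|\xi_1|\ge1/3$, this forces
$$|\xi_2|\ge0.08,\qquad|\xi_1|-|\xi_5|\ge0.01. \tag{7}$$
For the second inequality, note that a sum of five signs is odd. If all the moduli were within $0.01$ of $|\xi_1|$, we would have $|\sum\xi_j|\ge|\xi_1|-0.04>6\delta$.

Let $\nu=\min(1,N/K)$. Divide $I$ into $O(\nu^{-3/2})$ intervals $I'$ of length at most $\max(K,N)^{-3/2}$. By (6) and the $L^2$ and $H^1$ bounds on $u$,
$$\|f_j\|_{Y(I')}\lesssim1,\qquad\|f_j\|_\infty\lesssim(\nu K)^{1/2},\qquad\|f_j\|_{Y(I')}\lesssim\nu\ \text{ if }|\xi_j|\ge0.07 .$$
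Let $T_{I'}=K^2\int_{I'}\!\int|f_1\cdots f_5|$. The norms in the two cases below are over $I'\times\mathbb R$.

*Case 1: $|\xi_2|-|\xi_4|\ge0.01$.* Then (A3) applies to the pairs $(1,4)$ and $(2,5)$, and
$$T_{I'}\le K^2\|f_1f_4\|_{L^2}\|f_2f_5\|_{L^2}\|f_3\|_{L^\infty}\lesssim\nu^{5/2}K^{1/2}.$$

*Case 2: $|\xi_2|-|\xi_4|<0.01$.* Then $|\xi_4|\ge0.07$. By (7), (A3) and (A2),
$$T_{I'}\le K^2\|f_1f_5\|_{L^2}\|f_2\|_{L^6}\|f_3\|_{L^6}\|f_4\|_{L^6}\lesssim\nu^4K^{1/2}.$$

Summing over $I'$ and $K$ gives at most
$$C\sum_KK^{1/2}\min(1,N/K)\lesssim N^{1/2}.$$
This proves the claim. Lemma 9 yields $\|u(t)\|_{H^1}\le Ce^{Ct}(1+\|u(0)\|_{H^1})$. Since $\|v_{xx}\|_2\lesssim\|u_y\|_2+\|u\|_4^2$, the $H^2$ bound of Theorem 1 holds on $[0,T^*)$.

### Step 5. Higher derivatives

Suppose $T^*<\infty$. Constants may now depend on $\sup_{t<T^*}\|u\|_{H^1}$, which is finite. Let $n=k-1$ and $\tilde V=V+2bu^2$. Then
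$$u_t+u_{yyy}+\tilde Vu_y=-\tfrac12b'u^4-e'u^2 .$$
Since $w_y=u$ is bounded, the Gagliardo–Nirenberg inequalities give $\|h(w)u^j\|_{H^n}\lesssim\|u\|_{H^n}$ for $j\ge1$. Hence $\|\tilde V_y\|_{H^{n-1}}\lesssim\|u\|_{H^n}$. Also $\|\tilde V_y\|_\infty\lesssim1+\|u_y\|_\infty$. The standard commutator estimate
$$\|[\partial_y^n,\tilde V]u_y\|_2\lesssim\|\tilde V_y\|_\infty\|u\|_{H^n}+\|\tilde V_y\|_{H^{n-1}}\|u_y\|_\infty$$
now gives
$$\frac d{dt}\|u\|_{H^n}^2\lesssim(1+\|u_y\|_\infty)\|u\|_{H^n}^2 . \tag{8}$$
At the top order this is justified by Friedrichs mollification, since $\tilde V$ is Lipschitz.

Let $I=[t_0,t_1]\subset[0,T^*)$ with $|I|\le1$, and put $S=2+\sup_I\|u\|_{H^n}$. Divide $I$ into $K$ equal intervals $I'$. By (5), $\|\partial_yu_K\|_{Y(I')}\lesssim1$. Summing fourth powers in (A2) gives $\|\partial_yu_K\|_{L^4_IL^\infty}\lesssim1$. Bernstein's inequality also gives $\|\partial_yu_K\|_\infty\lesssim K^{-1/2}S$. Thus
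$$\int_I\|u_y\|_\infty\lesssim|I|^{3/4}\Big(1+\sum_K\min(1,K^{-1/2}S)\Big)\lesssim|I|^{3/4}\log S .$$
By (8),
$$S\le C(2+\|u(t_0)\|_{H^n})\,S^{C|I|^{3/4}}.$$
When $C|I|^{3/4}\le\frac12$, this bounds $S$ in terms of $\|u(t_0)\|_{H^n}$. Finitely many such steps bound $\|u\|_{H^n}$ on $[0,T^*)$.

Because $v_x=r^2u$ and $\partial_x=r\partial_y$, the norm $\|v\|_{H^k}$ is bounded too. This contradicts (L1) and proves Theorem 1. ∎

*Proof of Corollary 2.* (a) For a large constant $C_0$, the conserved quantity $H+C_0\int v^2$ is comparable to $\|v\|_{H^1}^2$ while $v$ stays in a fixed compact neighbourhood of $0$. For small data, Sobolev embedding and continuity keep $v$ in that neighbourhood.

(b) Suppose $S=\|v(t)\|_\infty\ge1$. For each $\eta>0$ we have $P(s)\le s^2(C_\eta+\eta|s|^{m+4})$. The two conservation laws give
$$S^{m+4}\lesssim\Big(\int\sqrt\kappa\,|vv_x|\Big)^2\lesssim\int\kappa v_x^2\lesssim1+C_\eta+\eta S^{m+4}.$$
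Taking $\eta$ small bounds $S$.

In both cases Theorem 1 applies. Uniqueness and continuous dependence come from (L1). ∎

## 4. Proof of Theorem 5

Orthonormalize the coordinate frame of $\Omega$. This identifies tangent vectors with complex numbers and $J$ with $i$. Along $\phi$ we have $\nabla_x=\partial_x+i\omega(\phi_x)$ for a real one-form $\omega$, and likewise for other derivatives.

### Step 1. Bounds at the energy level

The vector $z=\phi_x$ satisfies
$$\nabla_tz+U\nabla_xz=i\nabla_x(a\nabla_xz)+\nabla_zX+\partial_xX-U'z . \tag{9}$$
Hence $\frac d{dt}\|z\|_2^2\lesssim1+\|z\|_2^2$.

Along $\phi$ we have $|\nabla_tX|\lesssim|\nabla_xz|+|z|+|X|$, so $X$ remains in $L^2$. Insert (S) into $\frac d{dt}\|X\|_2^2=2\int\langle\nabla_{\phi_t}X,X\rangle$, and integrate the term containing $\nabla_xz$ by parts. This gives
$$\frac d{dt}\|X\|_2^2\lesssim1+\|z\|_2^2+\|X\|_2^2.$$
So $\|z\|_2+\|X\|_2$ is bounded on $[0,T)$. Constants below may depend on this bound.

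### Step 2. Constant dispersion and a gauge

Put $\sigma=-\frac12\log a$. Let $\lambda(t)=\int_{\mathbb T}e^{\sigma(\phi)}dx$ on $\mathbb T$, and $\lambda=1$ on $\mathbb R$. Then $\lambda\sim1$.

Use $\int_0^t\lambda^{-2}$ as the new time. This multiplies $a,U,X$ by $\lambda^2$. We keep the names $t,U,X$ for the new quantities. The new dispersion coefficient is $r^{-2}$, where $r=e^{\sigma(\phi)}/\lambda$. Set
$$y=y_0(t)+\int_0^xr\,dx'.$$
In the periodic case $y$ again has period $1$.

A dot denotes $\partial_t|_x+U\partial_x$. It equals $\partial_t+V\partial_y$, where $V=\dot y$ and $\partial_t$ is from now on taken at fixed $y$. Write $\sigma_y=\partial_y(\sigma(\phi))=r_y/r$. Then
$$\dot\phi=J(\nabla_y\phi_y+\sigma_y\phi_y)+X,\qquad V_y=\frac{\dot r}r+U'=d\sigma(\dot\phi)-\frac{\lambda'}\lambda+U'. \tag{10}$$

Let $\zeta=r^{-1/2}z=r^{1/2}\phi_y$. We have
$$r^{-1/2}\nabla_x(r^{-2}\nabla_xz)=(\nabla_y-\tfrac12\sigma_y)(\nabla_y+\tfrac12\sigma_y)\zeta .$$
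So (9) becomes
$$\dot\zeta+i\omega(\dot\phi)\zeta+\tfrac12V_y\zeta=i\big(\nabla_y^2+\tfrac12\sigma_{yy}-\tfrac14\sigma_y^2\big)\zeta+\nabla_\zeta X+r^{-1/2}\partial_xX-\tfrac12U'\zeta. \tag{11}$$

Define the one-forms $\beta=d\sigma\circ J$ and $\gamma=\omega+\frac12\beta$. Let $\mu(t)=\int_{\mathbb T}\gamma(\phi_x)dx$ on $\mathbb T$, and $\mu=0$ on $\mathbb R$. Then $|\mu|\lesssim1$. Define $\theta$, $R$ and $\psi$ by
$$\theta_y=\gamma(\phi_y)-\mu,\qquad R=\gamma(\phi_t)-\theta_t,\qquad R(t,0)=0,\qquad\psi=e^{i\theta}\zeta .$$
The condition on $R$ fixes the additive function of time in $\theta$ up to a constant. All three functions are periodic when $\mathbb D=\mathbb T$. Also $\|\psi\|_{L^2(dy)}=\|z\|_{L^2(dx)}\lesssim1$.

After conjugation by $e^{i\theta}$, the operator $\nabla_y$ becomes $\partial_y+iA$, and $\dot\zeta+i\omega(\dot\phi)\zeta$ becomes $\dot\psi+iB\psi$. Here
$$A=\mu-\tfrac12\beta(\phi_y),\qquad B=R+\mu V-\tfrac12\beta(\dot\phi).$$
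Put
$$Q=V+2A,\qquad W=\tfrac12\sigma_{yy}-\tfrac14\sigma_y^2-A^2-B .$$
Choose $y_0'=-(Ur+2A)|_{x=0}$, so that $Q=0$ at $x=0$. The right side of this formula does not depend on $y_0$.

A *coefficient* will mean a smooth function of $(x,\phi,\theta,\lambda,\mu)$ that is $2\pi$-periodic in $\theta$ and bounded, with all derivatives, on the range of its arguments. We write $\mathcal P_d$ for any polynomial of degree at most $d$ in $\psi,\bar\psi$ with such coefficients. If $\mathbb D=\mathbb R$, we require its constant term to vanish for $|x|\ge x_0$.

Since $\phi_y=r^{-1/2}e^{-i\theta}\psi$, the $y$-derivative of a coefficient $c$ has the form $c'+c''\psi+c'''\bar\psi$ with new coefficients. In particular $|c_y|\lesssim1+|\psi|$.

**Lemma 10.** *The functions $Q$ and $W$ are real, and*
$$\psi_t-i\psi_{yy}=F:=-Q\psi_y-\tfrac12Q_y\psi+iW\psi+\mathcal P_1, \tag{12}$$
$$Q_y=\operatorname{Re}(c_1\psi^2)+\mathcal P_0+q(t),\qquad W_y=c_0\,\partial_y|\psi|^2+\operatorname{Re}(c_2\psi\psi_y)+\mathcal P_3+\tilde q(t). \tag{13}$$
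*Here $c_0,c_1,c_2$ are coefficients, $c_0$ is real, and $q=\tilde q=0$ on $\mathbb R$. If $\|\psi(t)\|_{H^1}\le N$ with $N\ge1$, then at that time*
$$|Q|+|q|\lesssim1,\qquad|W|+|\tilde q|+\|F\|_2\lesssim N,\qquad|c_t|\lesssim|\psi_y|+N \tag{14}$$
*for each coefficient $c$.*

*Proof.* Equation (12) is (11) after conjugation.

We have $Q_y=V_y-\partial_y(\beta(\phi_y))$. By (10), the terms $\beta(\nabla_y\phi_y)$ cancel, and
$$Q_y=(d\sigma\otimes d\sigma-\nabla^2\sigma)(\phi_y,J\phi_y)+d\sigma(X)+U'-\lambda'/\lambda .$$
For a symmetric bilinear form $S$, the quadratic form $S(\xi,J\xi)$ changes sign under $\xi\mapsto J\xi$. It therefore has the form $\operatorname{Re}(c\xi^2)$. This proves the first formula in (13), with $q=-\lambda'/\lambda$.

It follows that $\|Q_y-q\|_1\lesssim1$. On $\mathbb T$ we have $\int Q_y=0$, so $|q|\lesssim1$. Since $Q$ vanishes at a point, $|Q|\lesssim1$.

Next, use the identities
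$$\sigma_{yy}=d\sigma(\nabla_y\phi_y)+\nabla^2\sigma(\phi_y,\phi_y),\qquad\beta(\dot\phi)=-d\sigma(\nabla_y\phi_y)-\sigma_y^2+\beta(X),$$
and $A^2+\mu V=\frac14\beta(\phi_y)^2+\mu Q-\mu^2$. They give
$$W=\tfrac12\nabla^2\sigma(\phi_y,\phi_y)-\tfrac34\sigma_y^2-\tfrac14\beta(\phi_y)^2+\tfrac12\beta(X)-R-\mu Q+\mu^2 .$$
Write $d\gamma(\xi,\xi')=h(\phi)\langle J\xi,\xi'\rangle$. Then
$$R_y=d\gamma(\phi_y,\dot\phi)+\mu'=h(\phi)\big(\tfrac12\partial_y|\phi_y|^2+\sigma_y|\phi_y|^2+\langle J\phi_y,X\rangle\big)+\mu' .$$
A real quadratic form in $\phi_y$ equals $c|\psi|^2+\operatorname{Re}(c'\psi^2)$ with $c$ real. The second formula in (13) follows, with $\tilde q=-\mu'-\mu q$.

By Step 1, $\|R_y-\mu'\|_1\lesssim N$. Arguing as for $Q$, we get $|\mu'|+|R|\lesssim N$. Since $|\psi|^2\lesssim N$, the bounds on $W$, $\tilde q$ and $F$ follow.

Finally, $|V|\lesssim1+|\psi|$. Hence $x_t=U-V/r$, $\phi_t=\dot\phi-V\phi_y$, $\theta_t=\gamma(\phi_t)-R$, $\lambda'$ and $\mu'$ are all $O(|\psi_y|+N)$. The chain rule bounds $c_t$. ∎

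These calculations are classical because $n\ge4$. Locally in time, $\psi\in L^\infty H^n$ and $\psi_t\in L^\infty L^2$, so $\psi\in C_tH^2$.

### Step 3. A modified energy

Let $\Pi=\operatorname{Im}(\bar\psi\psi_y)$. In this step, $\equiv$ means equality up to $O(N^2+N\|\psi\|_\infty^3)$, with $N$ as in Lemma 10.

From (12) and $\|\partial_y\mathcal P_1\|_2\lesssim N$,
$$\frac d{dt}\int\tfrac12|\psi_y|^2\equiv\int-Q_y|\psi_y|^2-\tfrac14Q_{yy}\,\partial_y|\psi|^2+W_y\Pi .$$
Insert (13). Apart from the quartic terms with two derivatives, the integrand is $O(|\psi_y|^2+(N+|\psi|^3)|\psi||\psi_y|)$. So, for some coefficients $c_3,c_4$,
$$\frac d{dt}\int\tfrac12|\psi_y|^2\equiv\int c_0\Pi\,\partial_y|\psi|^2+\operatorname{Re}\int\big(c_3\psi^2|\psi_y|^2+c_4|\psi|^2\psi_y^2\big).$$
Since $\partial_t|\psi|^2=-2\Pi_y+2\operatorname{Re}(\bar\psi F)$, we also have
$$\frac d{dt}\int\tfrac14c_0|\psi|^4=\int c_0\Pi\,\partial_y|\psi|^2+\int\Big(\tfrac14(c_0)_t|\psi|^4+(c_0)_y|\psi|^2\Pi+c_0|\psi|^2\operatorname{Re}(\bar\psi F)\Big).$$
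The last integral is $\equiv0$ by (14). Therefore $E=\int\frac12|\psi_y|^2-\frac14c_0|\psi|^4$ satisfies
$$\frac{dE}{dt}\equiv\operatorname{Re}\int\big(c_3\psi^2|\psi_y|^2+c_4|\psi|^2\psi_y^2\big). \tag{15}$$
Also $E=\frac12\|\psi\|_{H^1}^2+O(1+\|\psi\|_{H^1})$. Each monomial in (15) has exactly one conjugated factor.

### Step 4. The energy increment

Let $N\ge1$, $\sup_I\|\psi\|_{H^1}\le N$ and $|I|\le\tau(N):=1/N$. We claim that $E$ changes by $O(N)$ across $I$.

By (14), $\|\psi\|_{Y(I)}\lesssim1$. For each $K$, divide $I$ into $\lceil K/N\rceil$ equal intervals $I'$. They have length at most $1/K$. For each $m\in C_c^\infty(\mathbb R\setminus\{0\})$ we have
$$\sum_KK\sum_{I'}\|m(D/K)\psi\|_{Y(I')}^2\lesssim N. \tag{16}$$
Indeed, the terms with $K\le N$ contribute $O(N)$. For $K>N$, the $L^2$ energy inequality gives
$$\|f\|_{Y(I')}^2\lesssim|I'|^{-1}\int_{I'}\|f\|_2^2+|I'|\int_{I'}\|\mathcal Lf\|_2^2,$$
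and $|I'|\sim N|I|/K$. By almost orthogonality, these terms contribute
$$\lesssim\frac1{N|I|}\int_I\|\psi_y\|_2^2+\int_I\|F\|_2^2\lesssim N .$$

By (S1) and (16), $\|\psi_K\|_{L^4_IL^\infty}\lesssim(N/K)^{1/2}$ for $K>N$. The remaining low frequencies are covered by a single application of (S1) on $I$. Thus $\|\psi\|_{L^4_IL^\infty}\lesssim1$, and the error in (15) integrates to $O(N)$.

Apply Lemma 8 with $d=4$ and a small fixed $\delta$ to each term of (15). The first term in (2) is again $O(N)$. It remains to sum
$$T_{I'}=K^2\Big|\int_{I'}\!\int c^Kf_1f_2f_3\bar f_4\Big|.$$
This vanishes unless $|\xi_1+\xi_2+\xi_3-\xi_4|\le5\delta$. In that case at least two of the $|\xi_j|$ exceed $1/10$. We shall prove
$$T_{I'}\lesssim(K+NK^{-1/4})\prod_j\|f_j\|_{Y(I')}. \tag{17}$$

This suffices. For $K\le N$ there is one interval and the product is $O(1)$, so the sum is $O(N)$. For $K>N$, bound the product by the sum of the squares of two factors with $|\xi_j|>1/10$, and use (16).

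To prove (17), list the numbers $\xi_j$ in increasing order as $s_1\le s_2\le s_3\le s_4$.

*Transversal case: $s_3-s_1\ge3\delta$ and $s_4-s_2\ge3\delta$.* Take absolute values, use Cauchy–Schwarz, and apply (S2) to these two pairs. This gives $T_{I'}\lesssim K\prod\|f_j\|_{Y(I')}$.

*Nonresonant case.* Otherwise, three of the $\xi_j$ lie within $3\delta$ of some number $s$. Up to an error $O(\delta)$ and a permutation of the first three entries, $(\xi_1,\xi_2,\xi_3,\xi_4)$ is then
$$(s,s,s,3s)\qquad\text{or}\qquad(s,s,-s,s).$$
In particular $|s|\ge\frac19-O(\delta)$. On the product of the spectra, the function $\Phi(\eta)=\eta_1^2+\eta_2^2+\eta_3^2-\eta_4^2$ equals $(-6s^2+O(\delta))K^2$ or $(2s^2+O(\delta))K^2$. For small $\delta$, therefore, $|\Phi|\gtrsim K^2$ there.

Let $\mathcal B$ be the operator obtained by inserting the multiplier $1/\Phi$ in the product $f_1f_2f_3\bar f_4$. Cutting off $1/\Phi$ smoothly and using Fourier inversion, we can write
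$$\mathcal B(f_1,\dots,f_4)(y)=K^{-2}\int_{\mathbb R^4}\Theta(h)\,f_1\big(y+\tfrac{h_1}K\big)f_2\big(y+\tfrac{h_2}K\big)f_3\big(y+\tfrac{h_3}K\big)\bar f_4\big(y+\tfrac{h_4}K\big)\,dh,$$
where $\Theta$ is a Schwartz function independent of $K$. So $K^2\mathcal B$ obeys Hölder's inequality. By construction,
$$-if_1f_2f_3\bar f_4=\partial_t\mathcal B(f_1,\dots,f_4)-\sum_j\mathcal B(f_1,\dots,\mathcal Lf_j,\dots,f_4).$$

Multiply by $K^2c^K$ and integrate by parts in time. In the boundary terms and the terms with $\mathcal Lf_j$, place two factors in $L^2$ and two in $L^\infty$. By Bernstein's inequality, these terms are $\lesssim K\prod\|f_j\|_{Y(I')}$.

By (14), $\partial_tc^K$ has norm $O(N)$ in $L^2+L^\infty$. So the remaining term is at most
$$CN\int_{I'}\|f_1\|_\infty\|f_2\|_\infty\big(\|f_3\|_\infty+\|f_3\|_2\big)\|f_4\|_2\,dt\lesssim N|I'|^{1/4}\prod_j\|f_j\|_{Y(I')},$$
by (S1). Since $|I'|\le1/K$, this proves (17) and the claim.

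Lemma 9 now shows that $\|\psi\|_{H^1}$ is bounded on the whole time interval.

### Step 5. Higher derivatives

Now $\psi$, $Q$, $Q_y$ and $W$ are uniformly bounded. The rule for differentiating coefficients and the Gagliardo–Nirenberg inequalities give $\|\mathcal P_d\|_{H^n}\lesssim1+\|\psi\|_{H^n}$. By (13), $W_y=\partial_y\mathcal P_2+\mathcal P_3+\tilde q$. Hence
$$\|Q_y\|_{H^n}+\|W_y\|_{H^{n-1}}\lesssim1+\|\psi\|_{H^n}.$$
The usual product estimates then give $\|F+Q\psi_y\|_{H^n}\lesssim1+\|\psi\|_{H^n}$ and
$$\|[\partial_y^n,Q]\psi_y\|_2\lesssim\|Q_y\|_\infty\|\psi\|_{H^n}+\|Q_y\|_{H^n}\|\psi\|_\infty\lesssim1+\|\psi\|_{H^n}.$$
Since $Q$ is real and Lipschitz, Friedrichs mollification yields $\frac d{dt}\|\psi\|_{H^n}^2\lesssim1+\|\psi\|_{H^n}^2$. So $\|\psi\|_{H^n}$ is bounded.

Finally, $\phi_x=r^{1/2}e^{-i\theta}\psi$ and $\partial_x=r\partial_y$. Hence $\|\phi_x\|_{H^n}$ is bounded. ∎

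## 5. Applications of Theorem 5

Let $J_0$ be the Euclidean rotation by $\pi/2$, and view $g$ as a matrix. Then $J_0g=\sqrt{\det g}\,J$. The Euclidean variational derivative of $\mathcal D(\phi)=\frac12\int g(\phi_x,\phi_x)$ is $-g\nabla_x\phi_x$. Therefore
$$-J_0\,\frac{\delta\mathcal D}{\delta\phi}=aJ\nabla_x\phi_x,\qquad a=\sqrt{\det g}. \tag{18}$$
Rescaling $x$ preserves the form of (S), so Theorem 5 holds on circles of any length.

*Proof of Theorem 3.* Suppose $T^*<\infty$. On a circle, let $U$ be the conserved mean of $u$. On the line, let $U$ be smooth and equal to $u_\pm$ for $\pm x\ge1$. By the second equation of (EK), there is a function $\varphi$, periodic in the first case, such that
$$\varphi_x=u-U,\qquad\varphi_t=-\tfrac12u^2-G'(\rho)+\kappa\rho_{xx}+\tfrac12\kappa'\rho_x^2 .$$
For $\phi=(\rho,\varphi)$ and $g=\kappa(\rho)d\rho^2+\rho\,d\varphi^2$, the left side of (18) is
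$$\big(-(\rho\varphi_x)_x,\ \kappa\rho_{xx}+\tfrac12\kappa'\rho_x^2-\tfrac12\varphi_x^2\big).$$
So $\phi$ solves (S) with
$$a=\sqrt{\rho\kappa(\rho)},\qquad X=\big(-U'\rho,\ -G'(\rho)-\tfrac12U^2\big).$$

These data do not depend on $\varphi$. We may therefore take $\Sigma$ to be a compact interval of densities times $\mathbb R$. On the line, $U'$, $\partial_xX$ and $da(X)$ vanish for $|x|\ge1$. Moreover $X\in L^2$ initially, since (1) gives $G'(\rho_\pm)+\frac12u_\pm^2=0$.

Theorem 5 bounds $(\rho_x,u-U)$ in $H^n$ on $[0,T^*)$. The equation $\rho_t=-(\rho u)_x$ then bounds $\rho(t)-\rho(0)$ in $L^2$. This contradicts (L2). ∎

*Proof of Corollary 4.* System (EK) reads $\rho_t=-\partial_x(\delta\mathcal E/\delta u)$ and $u_t=-\partial_x(\delta\mathcal E/\delta\rho)$. Both variational derivatives lie in $H^1$, so $\mathcal E$ is conserved.

While $\rho$ takes its values in $(\rho_1,\rho_2)$, we have on the line, for every $x$,
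$$\mathcal E\ge\int\sqrt{2\kappa\mathcal G}\,|\rho_x|\ge\sum_\pm\Big|\int_{\rho_\pm}^{\rho(t,x)}\sqrt{2\kappa\mathcal G}\Big| .$$
On the circle, $\rho$ attains the value $\bar\rho$, so
$$2\Big|\int_{\bar\rho}^{\rho(t,x)}\sqrt\kappa\Big|\le\int\sqrt\kappa\,|\rho_x|\le\sqrt{2L\mathcal E}.$$
The strict inequalities in the hypothesis confine $\rho$ to a fixed compact subinterval of $(\rho_1,\rho_2)$. By continuity this persists up to $T^*$, and Theorem 3 applies.

For (a), and for constant states in (b), use Galilean invariance to make the reference velocity zero. Then subtract from $G$ its tangent line at the reference density (the mean density, for periodic data in (a)). In (a), all the integrals up to $\rho_1=0$ and $\rho_2=\infty$ diverge. In (b), take a small interval around the constant density and note that $\mathcal E$ is small.

A diffuse interface is monotone, and by (1) its energy is $|\int_{\rho_-}^{\rho_+}\sqrt{2\kappa\mathcal G}|$. Since $\mathcal G''(\rho_\pm)>0$, the strict inequalities hold for an interval slightly larger than its range. They persist under small perturbations in $H^1\times L^2$. ∎

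*Proof of Corollary 6.* Local existence and uniqueness hold in $H^\infty(\mathbb R)$ [P]. They also hold in $H^n(\mathbb T)$ for every large $n$, with a time depending on the norm [FI].

Normalize $G(0)=0$ and put $\rho=|\Psi|^2$. The mass $\int\rho$ and the energy $\int|\Psi_x|^2+\frac12\rho_x^2+G(\rho)$ are conserved. For each $\eta>0$ we have $-G(s)\le s(C_\eta+\eta s^3)$ on $s\ge0$. Hence
$$\|\rho\|_\infty^3\lesssim1+\|\rho_x\|_2^2\lesssim1+C_\eta+\eta\|\rho\|_\infty^3,$$
so $\Psi$ is uniformly bounded.

By (18), $\Psi$ solves (S) with $U=0$ and
$$g=|d\Psi|^2+\tfrac12(d\rho)^2,\qquad a=\sqrt{1+2\rho},\qquad X=-iG'(\rho)\Psi .$$
Here $da(X)=0$ and $X\in L^2$. Theorem 5 bounds the Sobolev norms on finite time intervals, which settles the periodic case. On $\mathbb R$, the equation then shows that $\Psi(t)$ converges in $H^\infty$ at any finite endpoint, so the solution continues past it. ∎
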